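\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\ads}{\mathbb{A}\mathrm{d}\mathbb{S}^3}
\newcommand{\HP}{\mathbb{HP}^3}
\newcommand{\T}{\mathcal{T}}
\newcommand{\QF}{\mathcal{QF}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Analytic transition of convex core doubles]{Analytic transition of convex core doubles\\ for arbitrary bending laminations}
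\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ and $\mu$ be filling measured laminations on a hyperbolic surface $\Sigma$ of finite type. We show that the hyperbolic, Half-pipe and Anti-de Sitter doubles of the convex cores bent along multiples of $(\lambda,\mu)$ form a single real-analytic path of singular projective structures on $\Sigma\times\mathbb S^1$. The path contains every multiple for which such a convex core exists. In particular, the Anti-de Sitter holonomies are the analytic continuation of the hyperbolic ones to imaginary bending. This extends a theorem of Diaf, which gives a continuous transition for weighted multicurves and small bending.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A geometric transition is a path of geometric structures which degenerates and, once rescaled, continues in another geometry. Danciger \cite{Dan13,Dan14} showed that hyperbolic and Anti-de Sitter (AdS) geometry are connected in this way through Half-pipe (HP) geometry, and gave the first examples in dimension three. Riolo and Seppi \cite{RS} gave examples in dimension four.

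The analogy between the two geometries is especially close for convex cores of quasi-Fuchsian manifolds. The boundary of such a core is bent along two measured laminations. In hyperbolic geometry, the pairs that occur were described by Bonahon--Otal \cite{BO} and Lecuire \cite{Lec}. They determine the manifold, by Dular--Schlenker \cite{DS24} for closed surfaces and by Dular \cite{Dul} for punctured ones. In AdS geometry and for closed surfaces, existence is due to Bonsante--Schlenker \cite{BS} and uniqueness to Prosanov--Schlenker--Smith \cite{PSS}. Thus a filling pair $(\lambda,\mu)$ gives a ray of convex cores in each geometry. We show that the two rays are halves of one analytic curve.

\subsection{Transition of doubles}
Diaf \cite[Theorem 1.1]{Diaf} considered filling \emph{weighted multicurves} $\lambda,\mu$. He proved that the doubles of the convex cores with bending data $(|t|\lambda,|t|\mu)$, hyperbolic for $t>0$ and AdS for $t<0$, fit into a \emph{continuous} path of projective structures for $t$ in a \emph{small interval} around $0$. Our main result removes the restrictions on the laminations and on the interval, and determines the regularity of the path. The appropriate parameter is $s=t|t|$.

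\begin{theorem}\label{main}
Let $\Sigma$ be an oriented surface of finite type and negative Euler characteristic, and let $\lambda,\mu$ be compactly supported measured laminations which fill $\Sigma$. Let $m\geq0$ be the largest weight of a closed leaf of $\lambda$ or $\mu$. Put $I=(-\infty,\pi^2/m^2)$, with $I=\R$ if there is no closed leaf, and
\[
L=(|\lambda|\times\{1\})\cup(|\mu|\times\{-1\}),\qquad M=(\Sigma\times\mathbb S^1)\setminus L .
\]
There is a real-analytic path $(\mathcal P_s)_{s\in I}$ of real projective structures on $M$ such that:
\begin{itemize}
\item for $s>0$, $\mathcal P_s$ is conjugate to the hyperbolic doubled convex core structure with bending data $(\sqrt s\,\lambda,\sqrt s\,\mu)$;
\item $\mathcal P_0$ is the HP doubled convex core structure with bending data $(\lambda,\mu)$;
\item for $s<0$, $\mathcal P_s$ is conjugate to the AdS doubled convex core structure with bending data $(\sqrt{-s}\,\lambda,\sqrt{-s}\,\mu)$.
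\end{itemize}
Each of these convex cores is determined by its bending data. A closed leaf of weight $a$ is a cone singularity, of angle $2(\pi-a\sqrt s)$, $-2a$ and $-2a\sqrt{-s}$ in the three cases. Each puncture of $\Sigma$ gives a cusp of $\mathcal P_s$.

The interval is maximal: there is no such hyperbolic convex core for $s\geq\pi^2/m^2$. As a function of $t$, where $s=t|t|$, the holonomy of $\mathcal P_s$ is locally $\mathcal C^{1,1}$, and no choice of conjugates makes it $\mathcal C^2$ at $t=0$.
\end{theorem}

Here \emph{real-analytic} means that the holonomy is real-analytic in $s$ and the developing map is continuous in $s$; see Definition \ref{def:analytic}. For weighted multicurves, restricting to small $s$ gives Diaf's theorem.

\subsection{The strategy of the proof}
Let $\T\subset\QF$ be the Teichm\"uller space and the quasi-Fuchsian space of $\Sigma$. Let $k_{\lambda,\mu}\in\T$ be the minimum of the length function $l_\lambda+l_\mu$, called the Kerckhoff point. An AdS holonomy is a point of $\T\times\T$ and an HP holonomy is a tangent vector to $\T$. The central step is to show that one holomorphic curve carries all three kinds of holonomy.

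\begin{theorem}[Transition of holonomy]\label{hol}
There is a holomorphic map $\mathcal R$ to $\QF$, defined on a neighbourhood of the cross $\R\cup i(-\pi/m,\pi/m)$ and sending $\R$ to $\T$, such that:
\begin{itemize}
\item for $0<t<\pi/m$, $\mathcal R(it)$ is the holonomy of the hyperbolic convex core with bending data $(t\lambda,t\mu)$;
\item for $t>0$, $(\mathcal R(t),\mathcal R(-t))$ is the holonomy of the AdS convex core with bending data $(t\lambda,t\mu)$;
\item $\mathcal R(0)=k_{\lambda,\mu}$, and $\mathcal R'(0)$ is the holonomy of the HP convex core with bending data $(\lambda,\mu)$.
\end{itemize}
\end{theorem}

So an arbitrarily short piece of either ray determines the whole of the other. For example, let $\alpha,\beta$ be simple closed curves meeting once on a punctured torus, with weights $a,b$. The formulae of Parker--Series \cite{PS} give $\sinh(l_\alpha/2)=\sin(bt/2)\cot(at/2)$ along the hyperbolic ray. Hence $\sinh(l_\alpha/2)=\sinh(bt/2)\coth(at/2)$ along the AdS ray.

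To prove Theorem \ref{hol}, we write a single equation for the two boundary metrics, with coefficients in Danciger's algebra $\R[\kappa]/(\kappa^2+s)$. At $s=0$ it is nondegenerate because length functions have positive Hessian. This is the argument used on each side separately by Bonahon \cite{Bon} and by Bonsante--Schlenker \cite{BS}.

For $s\neq0$, nondegeneracy is the infinitesimal rigidity of the convex core with respect to its bending laminations. Uniqueness does not imply this, and without it the ray could have singular points. In hyperbolic geometry it was obtained for multicurves by Bonahon--Otal \cite{BO}, from Hodgson--Kerckhoff rigidity, and for convex cocompact manifolds by Dular--Schlenker \cite{DS26}. The latter authors note that no AdS analogue is known. We need both geometries, with cusps, and give a common proof.

That proof follows the scheme of Prosanov--Schlenker--Smith \cite{PSS} for smooth strongly convex boundaries, which builds on \cite{Sch}: apply the Pogorelov transform, show that a generic representative of the deformation does not vanish near the limit set, and count zeros. Our boundary is pleated, so we count zeros using the nearest point projection, and we treat the limit set by the Borel--Cantelli lemma. The passage from angle-preserving to length-preserving deformations is used for ideal polyhedra in \cite{DMS}, and the final count is in the spirit of Pak's proof of Dehn's theorem \cite{Pak}.

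Once the holonomy is understood, we trivialize the family of convex cores together with their bending loci, and then double. As in \cite{Diaf}, we use a theorem of Siebenmann for the first step and reflections in the faces for the second.

\subsection{Organization of the paper}
Sections \ref{s:geo} and \ref{s:core} describe the three geometries and their convex cores. Section \ref{s:rig} proves infinitesimal rigidity, and Section \ref{s:hol} proves Theorem \ref{hol}. Section \ref{s:dev} treats the pleated surfaces and developing maps. Section \ref{s:double} completes the proof of Theorem \ref{main}. The Appendix contains a length estimate.

\section{Geometric transition from \texorpdfstring{$\Hy^3$ to $\ads$}{H3 to AdS3}}\label{s:geo}

\subsection{Real projective structures}
A real projective structure on a three-manifold $M$ is given by a local homeomorphism $\mathrm{Dev}:\widetilde M\to\mathbb{RP}^3$ which is equivariant under a holonomy representation $\pi_1(M)\to\mathrm{PGL}_4(\R)$.

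\begin{defi}\label{def:analytic}
A path of projective structures is \emph{real-analytic} if it is represented by pairs $(\mathrm{Dev}_s,\mathrm{hol}_s)$ such that $(x,s)\mapsto\mathrm{Dev}_s(x)$ is continuous and $s\mapsto\mathrm{hol}_s(\gamma)$ is real-analytic for every $\gamma\in\pi_1(M)$.
\end{defi}

\subsection{A common model}
For $s\in\R$, let
\[
q_s(x)=-x_0^2+x_1^2+x_2^2+sx_3^2,\qquad \X_s=\{[x]\in\mathbb{RP}^3: q_s(x)<0\},
\]
and write $\langle\cdot,\cdot\rangle$ for the bilinear form of $q_s$. Then $\X_1=\Hy^3$, $\X_0=\HP$ and $\X_{-1}=\ads$. For $s=t|t|\neq0$, the rescaling map $\mathrm{diag}(1,1,1,1/|t|)$ carries $\Hy^3$ or $\ads$ onto $\X_s$. All these spaces contain the plane $\Hy^2=\{x_3=0\}$, with normal $e_3=(0,0,0,1)$.

Following \cite{Dan14}, let $\B_s=\R[\kappa]/(\kappa^2+s)$, with conjugation $\bar\kappa=-\kappa$. Identify $x\in\R^4$ with the Hermitian matrix
\[
X=\begin{pmatrix}x_0+x_1&x_2-\kappa x_3\\ x_2+\kappa x_3&x_0-x_1\end{pmatrix},\qquad -\det X=q_s(x).
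\]
The group $\SL(\B_s)$ acts by $X\mapsto gXg^*$, and induces the identity component of the isometry group of $\X_s$. The resulting $4\times4$ matrix is polynomial in $s$ and in the real coordinates of $g$. We identify $\B_s$ with $\C$ by $\kappa\mapsto i\sqrt s$ when $s>0$, and with $\R\oplus\R$ by $\kappa\mapsto(\sqrt{-s},-\sqrt{-s})$ when $s<0$.

If $e\in\mathfrak{sl}_2(\R)$ generates the unit speed translation along a geodesic of $\Hy^2$, then $\exp(\kappa ae)$ is a rotation about that geodesic. Its angle is $a\sqrt{|s|}$ if $s\ne0$, and $a$ if $s=0$. We call $a$ its \emph{normalized angle}.

\subsection{Evaluation at \texorpdfstring{$\kappa$}{kappa}}
Let $\phi$ be holomorphic on an open set invariant under $z\mapsto-z$ and $z\mapsto\bar z$, with $\phi(\bar z)=\overline{\phi(z)}$. If $z$ is in this set and $z^2=-s$, put
\begin{equation}\label{eval}
\phi(\kappa)=\frac{\phi(z)+\phi(-z)}{2}+\kappa\,\frac{\phi(z)-\phi(-z)}{2z}\in\B_s .
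\end{equation}
For $s=0$ this means $\phi(0)+\kappa\phi'(0)$. The map $\phi\mapsto\phi(\kappa)$ is a ring homomorphism, and we apply it entrywise to matrices. Both coefficients in \eqref{eval} are even holomorphic functions of $z$. They are therefore \emph{real-analytic functions of $s$}, including at $s=0$.

\section{Convex core structures}\label{s:core}

\subsection{Preliminaries}
Let $\Gamma=\pi_1(\Sigma)$. Fix a reference hyperbolic metric of finite area on $\Sigma$, and let $\partial\widetilde\Sigma$ be its circle at infinity. Measured laminations are compactly supported. Two nonzero laminations $\lambda,\mu$ \emph{fill} if $i(\lambda,\nu)+i(\mu,\nu)>0$ for every nonzero measured lamination $\nu$. This is an open condition, and it implies that $\lambda$ and $\mu$ have no common leaf.

We lift representations to $\SL$. The complex manifold $\QF$ is open in the variety of characters with the same peripheral traces, and $\T$ is its real locus. For $h\in\QF$, let $\sigma_h$ be the representative whose limit map $\zeta_h:\partial\widetilde\Sigma\to\mathbb{CP}^1$ sends three chosen, positively ordered points to $0,1,\infty$. Both $\sigma_h$ and $\zeta_h(\theta)$ are holomorphic in $h$ and real on $\T$, and $\zeta_h(\theta)$ is jointly continuous.

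Let $Y_\lambda$ be the infinitesimal left earthquake along $\lambda$, a vector field on $\T$.

\begin{theorem}[\cite{Ker85,Ker92}, {\cite[\S3]{Wol}}]\label{kerck}
The field $Y_\lambda$ is, up to a fixed nonzero constant, the Weil--Petersson symplectic gradient of $l_\lambda$. If $\lambda,\mu$ fill, then $l_\lambda+l_\mu$ is proper and has a unique critical point $k_{\lambda,\mu}$. Its Hessian at this point is positive definite.
\end{theorem}

\subsection{Bending cocycle}
The \emph{strata} of $\lambda$ are the leaves and complementary regions of its lift to $\widetilde\Sigma$. For an oriented leaf $\ell$, let $e_\ell(h)\in\mathfrak{sl}_2(\C)$ generate the unit speed translation from the initial to the final point of $\zeta_h(\partial\ell)$.

Fix a complementary region $F_0$. Given a stratum $S$, parametrize the leaves met by a geodesic arc from $F_0$ to $S$ by their transverse measure, as $u\mapsto\ell(u)$, and orient them to cross the arc from right to left. Let $B_\lambda(z,h;S)$ be the final value of the solution of
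\begin{equation}\label{ode}
\frac{dB}{du}=z\,B\,e_{\ell(u)}(h),\qquad B(0)=1 .
\end{equation}
If $S$ is a leaf with an atom, we may stop at any $u$ with $\ell(u)=S$. This is the bending cocycle of \cite{EM}. The coefficient in \eqref{ode} is bounded and measurable in $u$ and holomorphic in $(z,h)\in\C\times\QF$, so $B_\lambda$ is holomorphic in $(z,h)$. The formula $\rho_\lambda(z,h)(\gamma)=B_\lambda(z,h;\gamma F_0)\sigma_h(\gamma)$ defines a representation with unchanged peripheral traces, and
\begin{equation}\label{equiv}
B_\lambda(z,h;\gamma S)=\rho_\lambda(z,h)(\gamma)\,B_\lambda(z,h;S)\,\sigma_h(\gamma)^{-1}.
\end{equation}
Write $E_\lambda(z,h)$ for its conjugacy class. On $\R\times\T$, this is the left earthquake flow.

For $h\in\T$ we can substitute $z=\kappa$. The \emph{positive bending map} $\Hy^2\to\X_s$ is $p\mapsto B_\lambda(\kappa,h;S)\,p$, where $S$ is the stratum containing $p$ in the metric $h$. The \emph{negative bending map} is obtained with $-\kappa$.

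\subsection{Convex cores in the three geometries}
A representation $\rho:\Gamma\to\SL(\B_s)$ is \emph{quasi-Fuchsian} if it defines a point of $\QF$ ($s>0$), of $\T\times\T$ ($s<0$), or of the tangent bundle of $\T$ ($s=0$). Its limit maps, or the limit map and its derivative when $s=0$, give an equivariant embedding
\[
\xi:\partial\widetilde\Sigma\to\partial\X_s,\qquad \xi(\theta)=[w(\theta)w(\theta)^*],\quad w(\theta)\in\B_s^2 .
\]
This curve lifts to $\R^4$ so that $\langle\xi(\theta),\xi(\theta')\rangle<0$ for $\theta\neq\theta'$. Let $\Lambda$ be its image and let $K$ be the projectivized convex hull of the lift. Then $K$ is compact in an affine chart, $K\setminus\Lambda\subset\X_s$, and
\begin{equation}\label{tangent}
K\cap\xi(\theta)^\perp=\{\xi(\theta)\}\qquad\text{for all }\theta .
\end{equation}
If $K$ has interior points, then $\partial'K=\partial K\setminus\Lambda$ has two components $\partial_\pm K$.

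\begin{defi}
A \emph{convex core structure} on $\Sigma\times[0,1]$ has quasi-Fuchsian holonomy and a developing map which is a homeomorphism onto $K\setminus\Lambda$. It has \emph{normalized bending data} $(\lambda,\mu)$ and \emph{boundary metrics} $h_\pm\in\T$ if, after composition with isometries, the positive bending map of $(\lambda,h_+)$ and the negative bending map of $(\mu,h_-)$ are equivariant homeomorphisms onto $\partial_+K$ and $\partial_-K$.
\end{defi}

We identify two such structures when their holonomies are conjugate. The definition implies
\begin{equation}\label{E}
E_\lambda(\kappa,h_+)=E_\mu(-\kappa,h_-).
\end{equation}
For $s\neq0$, it says exactly that the induced metrics on the boundary are $h_\pm$ and that the bending laminations are $\sqrt{|s|}\,\lambda$ and $\sqrt{|s|}\,\mu$; see \cite{EM,Mess,BB}. The \emph{faces} of $K$ are the images of the complementary regions. We will use the following results.

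\begin{theorem}[\cite{Mess,BB}]\label{mess}
For $s<0$, every solution $(h_+,h_-)\in\T\times\T$ of \eqref{E} comes from an AdS convex core structure with normalized bending data $(\lambda,\mu)$.
\end{theorem}

\begin{theorem}\label{hyp}
Let $\lambda,\mu$ fill and let $t>0$. A hyperbolic convex core structure with bending laminations $(t\lambda,t\mu)$ exists if and only if $tm<\pi$ \cite{BO,Lec}. It is unique and depends continuously on these laminations \cite{DS24}, \cite[Corollary C]{Dul}. Its boundary metrics vary continuously \cite{KS}. As $t\to0$, the holonomy and both boundary metrics converge to $k_{\lambda,\mu}$ \cite{Ser,KS}.
\end{theorem}

\subsection{Dynamics and cusps}
In this subsection we consider a family of quasi-Fuchsian representations $\rho_s$, whose hulls $K_s$ have interior points and are bounded by bending maps along $\lambda$ and $\mu$. We assume that $\rho_s$, $\xi_s$, the boundary metrics and the isometries which position the bending maps are continuous in $s$. The family may consist of one representation.

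Say that a sequence $\gamma_n\in\Gamma$ has \emph{poles} $(a,b)$ if $\gamma_np\to a$ and $\gamma_n^{-1}p\to b$ in $\partial\widetilde\Sigma$, for $p\in\widetilde\Sigma$. Every sequence of distinct elements has a subsequence with poles.

\begin{lemma}\label{ns}
If $\gamma_n$ has poles $(a,b)$ and $s_n\to s$, then $\rho_{s_n}(\gamma_n)$ converges to $\xi_s(a)$, locally uniformly on $\mathbb{RP}^3\setminus\xi_s(b)^\perp$. In particular, $\Gamma$ acts freely and properly on $\{(x,s):x\in K_s\setminus\Lambda_s\}$.
\end{lemma}

\begin{proof}
Let $T,T'$ be subsequential limits of the normalized matrices of $\rho_{s_n}(\gamma_n)^{\pm1}$. For $\theta\neq b$, equivariance gives $T\xi_s(\theta)\in\R\xi_s(a)$. These $\xi_s(\theta)$ span $\R^4$, so the image of $T$ is $\xi_s(a)$. Likewise the image of $T'$ is $\xi_s(b)$.

The forms $\langle Tx,x'\rangle$ and $\langle x,T'x'\rangle$ are nonzero, also when $s=0$. They are proportional because $\rho_{s_n}$ preserves $q_{s_n}$. Hence $\ker T=\xi_s(b)^\perp$, which gives the convergence. Properness follows from \eqref{tangent}, and $\Gamma$ is torsion-free.
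\end{proof}

For the $j$-th puncture, choose a peripheral generator $\gamma_j$ with fixed point $\theta_j$. Each of $\partial_\pm K_s$ contains a $\gamma_j$-invariant horodisc inside a face. Apply an isometry, continuous in $s$, so that the upper face lies in $\Hy^2$ and $\gamma_j$ acts as $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. In the affine chart
\[
X=\begin{pmatrix}u_1&u_2-\kappa u_3\\u_2+\kappa u_3&1\end{pmatrix},\qquad -q_s=u_1-u_2^2-su_3^2,
\]
the element $\gamma_j$ adds $1$ to $u_2$ and preserves $u_3$ and $u_1-u_2^2$. Its invariant planes in this chart are the level sets of $u_3$. So the two faces lie in planes $u_3=0$ and $u_3=w_j\neq0$. By convexity, for large $R$, the \emph{cusp region}
\begin{equation}\label{cusp}
H_j(R)=\{u_1-u_2^2\geq R,\ \ 0\le u_3/w_j\le1\}
\end{equation}
equals $K_s\cap\{u_1-u_2^2\geq R\}$. Its closure is $H_j(R)\cup\{\xi_s(\theta_j)\}$, which shrinks to $\xi_s(\theta_j)$ as $R\to\infty$.

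Choose a set $\Gamma_j$ of representatives of $\Gamma/\langle\gamma_j\rangle$ such that the points $\gamma^{-1}p$, $\gamma\in\Gamma_j$, lie in a fundamental strip for $\gamma_j$. Since the orbit of $p$ avoids a horodisc at $\theta_j$, no sequence in $\Gamma_j$ has second pole $\theta_j$.

\begin{lemma}\label{cusps}
For $R$ large, locally uniformly in $s$, the regions $\rho_s(\gamma)H_j(R)$, $\gamma\in\Gamma_j$, are pairwise disjoint and locally finite in $K_s\setminus\Lambda_s$. Their complement is relatively compact modulo $\Gamma$.
\end{lemma}

\begin{proof}
Local finiteness follows from Lemma \ref{ns} and the choice of $\Gamma_j$. Suppose that $s_n\to s$, $R_n\to\infty$, and $\rho_{s_n}(\eta_n)H_i(R_n)$ meets $H_j(R_n)$, where $\eta_n\theta_i\neq\theta_j$. Multiply $\eta_n$ on both sides by peripheral elements so that $\eta_n\theta_i$ stays away from $\theta_j$ and $\eta_n^{-1}\theta_j$ stays away from $\theta_i$. A constant subsequence is impossible, since the two regions would shrink to different points. Otherwise we may assume that $\eta_n$ has poles $(a,b)$. Disjointness of standard horodiscs in $\widetilde\Sigma$ gives $a\neq\theta_j$ and $b\neq\theta_i$. This contradicts Lemma \ref{ns}.

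The quotient $(K_s\setminus\Lambda_s)/\Gamma$ is a three-manifold bounded by two copies of $\Sigma$, and both inclusions are homotopy equivalences. Removing the cusp regions leaves a deformation retract $C'$ with compact boundary. This boundary vanishes in $H_2(C';\mathbb Z/2)$: the group is zero if $\Sigma$ has punctures, and otherwise the two components are homologous. Thus $H_3(C',\partial C';\mathbb Z/2)\neq0$, and $C'$ is compact.
\end{proof}

\section{Infinitesimal rigidity of the convex core}\label{s:rig}

\begin{theorem}\label{rigid}
Let $s\neq0$. Consider a convex core structure with filling normalized bending data $(\lambda,\mu)$ and boundary metrics $h_\pm$. The maps $E_\lambda(\kappa,\cdot)$ and $E_\mu(-\kappa,\cdot)$, from $\T$ to $\QF$ or to $\T\times\T$, are immersions at $h_+$ and $h_-$, and their differentials have complementary images.
\end{theorem}

After rescaling we assume $s=\pm1$, and we put $\g=\mathfrak{sl}_2(\B_s)=\mathfrak{so}(q_s)$. Move an interior point of $K$ to $o=(1,0,0,0)$. Since $o^\perp$ misses $K$, the set $K$ is a compact convex body in the chart $x=(1,y)$, $y\in\R^3$. Put
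\[
Q(y)=y_1^2+y_2^2+sy_3^2.
\]
Then $Q\leq1$ on $K$, with equality exactly on $\Lambda$. Nearby points of $\partial'K$ are joined by spacelike segments; this is also visible in \eqref{close} below. A dot between vectors denotes the Euclidean product.

\subsection{A degree count}
A \emph{flex} is a map $W:\partial'K\to\R^3$ such that, for each fixed $y$ and as $y'\to y$ in $\partial'K$,
\begin{equation}\label{flex}
\begin{gathered}
|W(y')-W(y)|=O(|y'-y|),\\ (W(y')-W(y))\cdot(y'-y)=o(|y'-y|^2).
\end{gathered}
\end{equation}
A \emph{centre} of a vector field is an interior point of a face, near which the component of the field tangent to the face is a nonzero infinitesimal rotation about that point.

\begin{prop}\label{count}
Let $W:K\setminus\Lambda\to\R^3$ be continuous. Suppose that:
\begin{enumerate}
\item on $\partial'K$, $W$ is a locally uniform limit of flexes;
\item for some $r_0<1$, $W(y)\notin\R\nabla Q(y)$ whenever $Q(y)\geq r_0$.
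\end{enumerate}
Then $W$ has at most two centres.
\end{prop}

\begin{proof}
Suppose there are three. Increase $r_0$ so that $r_0>0$ and the centres lie in $\{Q<r_0\}$. Add to $W$ a smooth field supported near each centre and normal to its face. This preserves (1) and (2), and lets us assume that $W$ is a nonzero inward normal at each centre.

Fix $r_1\in(r_0,1)$ and put $K_1=K\cap\{Q\leq r_1\}$. By (1) and Tietze's theorem, there is a continuous field $W'$ on $K_1$, arbitrarily close to $W$, which agrees with a flex on $\partial K\cap K_1$. By the first condition in \eqref{flex}, $W'(\partial K\cap K_1)$ has measure zero. Adding a small constant, we may assume that it omits $0$. Condition (2) still holds for $W'$ on $K_1$.

Let $P=\chi(-\sqrt{1-Q})$, where $\chi$ is smooth, convex and nondecreasing. Choose $\chi$ so that $P=0$ on $\{Q\leq r_0\}$ and $\nabla P(y)\cdot y>|W'(y)\cdot y|$ on $K\cap\{Q=r_1\}$. The function $\sqrt{1-Q}$ is concave on spacelike segments, so $P$ is convex on them. For small $\epsilon>0$, set
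\[
G_\pm(y)=\pm W'(y)+\nabla P(y)+\epsilon y,\qquad \Phi_\pm(z)=G_\pm(\pr z)+z-\pr z,
\]
where $\pr:\R^3\to K$ is the nearest point projection. (These are \emph{normal maps} in the sense of \cite{Rob}.) We count their zeros in
\[
U=\{z:|z|<R,\ Q(\pr z)<r_1\},\qquad R\text{ large}.
\]

\emph{The total degree.} If $Q(\pr z)=r_1$, then $z$ and $\Phi_\pm(z)$ both have positive product with $\pr z$, since $0\in K$. If $|z|=R$, then $|\Phi_\pm(z)-z|<|z|$. So the linear homotopy to the identity has no zero on $\partial U$, and $\deg(\Phi_\pm,U)=1$.

\emph{Zeros in $K$.} Here $\Phi_\pm=G_\pm$, and $\nabla P$ is a multiple of $\nabla Q$. For small $\epsilon$ there are therefore no zeros on $\partial K$ or in $\{Q\geq r_0\}$. On $U_0=\operatorname{int}K\cap\{Q<r_0\}$, the degrees of $\Phi_\pm$ are those of $\pm W'$. They are opposite, because the dimension is odd. Hence
\begin{equation}\label{two}
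\deg(\Phi_+,U\setminus K)+\deg(\Phi_-,U\setminus K)=2 .
\end{equation}

\emph{Zeros outside $K$.} Let $z$ be such a zero and let $z'\neq z$ be close to it. Put $y=\pr z$ and $y'=\pr z'$. If $y'=y$, then $\Phi_\pm(z')=z'-z$. Otherwise, convexity of $K$ gives $\big((z'-y')-(z-y)\big)\cdot(y'-y)\geq0$. Together with \eqref{flex} and the convexity of $P$, this yields
\[
\Phi_\pm(z')\cdot(y'-y)\geq\epsilon|y'-y|^2+o(|y'-y|^2)>0,\qquad (z'-z)\cdot(y'-y)>0 .
\]
In both cases the segment from $\Phi_\pm(z')$ to $z'-z$ avoids $0$. Thus $z$ is an isolated zero of index $+1$. By \eqref{two}, $\Phi_+$ has at most two zeros outside $K$.

On the other hand, take a small disc around each centre in its face. If $W'$ is close to $W$ and $\epsilon$ is small, the tangential part of $G_+$ has degree one on this disc, and its normal part points inward. So $G_+(y)$ is a nonzero inward normal at some point $y$ of the disc, and $y-G_+(y)$ is a zero of $\Phi_+$ outside $K$. We obtain three distinct zeros, a contradiction.
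\end{proof}

\subsection{The vector field of a deformation}
We regard a vector field on $K\setminus\Lambda$ as a map $Z$ from the cone over this set to $\R^4$, homogeneous of degree one, with $\langle Z(x),x\rangle=0$. Its \emph{Pogorelov transform} is $W(y)=(Z_1,Z_2,sZ_3)(1,y)$. For $x=(1,y)$ and $x'=(1,y')$ we have
\begin{equation}\label{pog}
(W(y')-W(y))\cdot(y'-y)=-\langle Z(x),x'\rangle-\langle Z(x'),x\rangle .
\end{equation}
Elements of $\g$ therefore become Euclidean Killing fields. Also, $W(y)\in\R\nabla Q(y)$ if and only if $Z(x)\wedge x\wedge o=0$. In that case we call $Z$ \emph{radial} at $x$.

Suppose that variations $\dot h_\pm$ of the boundary metrics have the same image under the two differentials in Theorem \ref{rigid}. Multiply the two bending cocycles on the left by isometries depending on the deformation parameter. We can arrange that they both give the holonomy $\rho$ of $K$ and the same cocycle $c(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$. We write $B$ for either of these modified cocycles.

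Each face $F$ has a normal $n_F=\pm B(F)e_3$, with sign chosen so that $\langle\cdot,n_F\rangle\leq0$ on $K$. Its variation is $\dot n_F=M_Fn_F$, where $M_F=\dot B(F)B(F)^{-1}\in\g$.

\begin{lemma}\label{field}
There is a continuous vector field $Z$ on $K\setminus\Lambda$ with the following properties.
\begin{enumerate}
\item $Z(\rho(\gamma)x)=\rho(\gamma)Z(x)+\kappa c(\gamma)\rho(\gamma)x$.
\item Its Pogorelov transform is a locally uniform limit of flexes on $\partial'K$.
\item On each face $F$, $Z(x)-(\kappa M_F)x$ is a multiple of $n_F$.
\item On $H_j(R)$, in the chart $x_0=1$, $Z(x)$ agrees modulo $\R x$ with a bounded field whose limit values at $\xi(\theta_j)$ lie in a segment of $\xi(\theta_j)^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define $Z$ on $\partial_+K$. On $\partial_-K$ the construction is the same, with $-\kappa$ in place of $\kappa$ under the integral signs below. Identify $\widetilde\Sigma$ with the hyperboloid $\Hy^2$ using $h_+$, and write $f(p)=B(p)p$ for the bending map. Extend the lift of $\lambda$ to a $\Gamma$-invariant geodesic lamination $\hat\lambda$ whose complementary regions are ideal triangles.

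Let $v$ be a continuous vector field on $\partial\Hy^2$. For $p\in\Hy^2$, choose $a_p\in\mathfrak{sl}_2(\R)$ which agrees with $v$ at the ideal vertices of the leaf or triangle of $\hat\lambda$ containing $p$. On a leaf $\ell$ we write $a_\ell$; it is defined modulo $e_\ell$. Put
\begin{equation}\label{Ap}
\begin{gathered}
A_p=M_{F_0}+\int_{F_0}^p\Ad_B\big(\kappa[a_\ell,e_\ell]\big)\,du+\Ad_{B(p)}a_p,\\ Z^v(f(p))=(\kappa A_p)f(p).
\end{gathered}
\end{equation}
The ambiguity in $a_\ell$ has no effect, since $\kappa e_\ell$ vanishes on $\ell$. Neither does the choice of stopping point in an atom, since there $\frac{d}{du}\Ad_Ba_\ell=\Ad_B(\kappa[e_\ell,a_\ell])$.

For real $a$, the matrix model gives $(\kappa a)(ww^T)=\pm\det(aw,w)e_3$. Thus $(\kappa a_p)p=\varphi(p)e_3$, where, in the Klein model, $\varphi$ is the affine interpolation of the boundary values given by $v$. In particular, $\varphi$ is bounded by a multiple of $\|v\|_\infty$, and $\varphi(p)$ has a limit as $p$ tends to a point of the circle. It also follows that $Z^{v_n}\to Z^v$ locally uniformly whenever $v_n\to v$ uniformly.

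\emph{Smooth $v$ gives a flex.} In this case the interpolants $a_p$ on triangles are uniformly bounded, being given by divided differences of $v$. Fix $p$ and let $p'\to p$. Put $\delta=d(p,p')$ and let $\beta$ be the $\lambda$-measure of the open segment $(p,p')$, so $\beta\to0$. At atoms we choose $B(p)$ and $B(p')$ so that only this open segment is integrated over. Each $\kappa e_\ell$ in that integral is $O(\delta)$ at $p$ and at $p'$. Therefore
\begin{equation}\label{close}
B(p')^{-1}B(p)p=p+O(\beta\delta),\qquad B(p)^{-1}B(p')p'=p'+O(\beta\delta).
\end{equation}
In particular $|f(p')-f(p)|$ is comparable to $\delta$. From \eqref{Ap} and \eqref{ode},
\[
A_{p'}-A_p=\int_p^{p'}\Ad_B\big(\kappa[a_\ell-a_p,e_\ell]\big)\,du+\Ad_{B(p')}(a_{p'}-a_p).
\]
The endpoints of a leaf $\ell$ of $\hat\lambda$ meeting $[p,p']$ are $O(\delta)$-close to vertices of the stratum of $p$, where $v-a_p$ vanishes. So we can choose $a_\ell=a_p+O(\delta)$. If $p'$ lies in a triangle entered through such a leaf $\ell$, then $a_{p'}-a_\ell$ is a bounded multiple of $e_\ell$. In all cases $(\kappa(a_{p'}-a_p))p'=O(\delta)e_3$. Hence
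\[
Z^v(f(p'))-(\kappa A_p)f(p')=Nf(p')+O(\delta)B(p')e_3,
\]
where $N\in\g$ and $|N|=O(\beta\delta)$. This gives the first condition in \eqref{flex}.

Now take the product with $f(p)$. By skew-symmetry of $\kappa A_p$, the left side becomes $\langle Z^v(f(p')),f(p)\rangle+\langle Z^v(f(p)),f(p')\rangle$. On the right,
\[
\langle Nf(p'),f(p)\rangle=\langle N(f(p')-f(p)),f(p)\rangle=O(\beta\delta^2),
\]
and $\langle B(p')e_3,f(p)\rangle=O(\beta\delta)$ by \eqref{close}. The total is $o(\delta^2)$. By \eqref{pog}, the second condition in \eqref{flex} holds.

\emph{The field on the boundary.} Take for $v$ the variation of $\zeta_h$ in the direction $\dot h_+$, and set $Z=Z^v$. This $v$ is continuous, so it is a uniform limit of smooth fields, and (2) follows. We have $\dot e_\ell=[a_\ell,e_\ell]$. Differentiating \eqref{ode} then shows that $A_p=\dot B(p)B(p)^{-1}+\Ad_{B(p)}a_p$, where the stratum is held fixed. This gives (3).

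With $\sigma=\sigma_{h_+}$, we may take $a_{\gamma p}=\Ad_{\sigma(\gamma)}a_p+\dot\sigma(\gamma)\sigma(\gamma)^{-1}$. Differentiating \eqref{equiv} gives $A_{\gamma p}=\Ad_{\rho(\gamma)}A_p+c(\gamma)$, which is (1).

\emph{Extension to the interior.} In the coordinates of \eqref{cusp}, interpolate $Z$ linearly in $u_3$ between the two faces, and project to $x^\perp$. This respects (1) for $\gamma_j$. On each face $Z$ has a limit at $\xi(\theta_j)$, as $\varphi$ does, so (4) holds. Use (1) to define $Z$ on the translates of the cusp regions. Finally, fields satisfying (1) are sections of an affine bundle over $(K\setminus\Lambda)/\Gamma$, and a section over a closed subset extends continuously.
\end{proof}

\subsection{Behaviour near the limit set}

\begin{lemma}\label{band}
For almost every $A\in\g$, the set where $Z-A$ is radial is relatively compact in $K\setminus\Lambda$.
\end{lemma}

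\begin{proof}
Let $D_j$ be the closure of $H_j(R)$ in $K$. By Lemma \ref{cusps}, there is a compact set $D_0\subset K\setminus\Lambda$ such that, with $\Gamma_0=\Gamma$, the \emph{tiles} $\rho(\gamma)D_j$, $\gamma\in\Gamma_j$, $j\geq0$, cover $K\setminus\Lambda$. We restrict $A$ to a fixed ball of $\g$. Constants below do not depend on $\gamma$ or $A$.

Write $\rho(\gamma)=k_1dk_2$, where $k_1,k_2$ lie in the standard maximal compact subgroup and $d$ acts by $\zeta\mapsto e^{-r}\zeta$. For $s=1$ we have $r\geq0$, and we put $\|r\|=2r$. For $s=-1$ we have $r=(r_1,r_2)$ with $r_i\geq0$, and we put $\|r\|=r_1+r_2$. Then
\begin{equation}\label{sum}
\sum_{\gamma\in\Gamma}(1+\|r\|)^2e^{-\|r\|}<\infty .
\end{equation}
Indeed, a quasi-Fuchsian group in $\Hy^3$ has critical exponent less than $2$ \cite{Sul,Tuk}. In the AdS case the summand is at most a constant times $e^{-3r_1/2}+e^{-3r_2/2}$, and Fuchsian groups have exponent at most $1$.

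The cocycle $c$ is tangent to a quasiconformal deformation, in each factor if $s=-1$. So there is a vector field $V$ on the sphere, or one on each circle, with $V=\rho(\gamma)_*V+\kappa c(\gamma)$ and modulus of continuity $O(\epsilon\log(1/\epsilon))$; see \cite{Ahl}. Choose $A_\gamma\in\g$, bounded independently of $\gamma$, which equals $V$ at $k_1(0)$. Then
\[
\Ad_{\rho(\gamma)}^{-1}(\kappa c(\gamma)-A_\gamma)=\rho(\gamma)^{-1}_*(V-A_\gamma)-V .
\]
On $k_2^{-1}\{|\zeta|\leq1\}$ the right side is $O(1+\|r\|)$, factor by factor. The left side is an element of $\g$, so its norm satisfies the same bound.

The map $\Ad_d^{-1}$ multiplies $\B_s\partial_\zeta$ by $e^r$, with real Jacobian $e^{\|r\|}$, and is bounded on the other two weight spaces. Put $\mathfrak n_\gamma=\Ad_{k_2}^{-1}(\B_s\partial_\zeta)$. We obtain
\[
\Ad_{\rho(\gamma)}^{-1}(\kappa c(\gamma)-A)=N_\gamma(A)+O(1+\|r\|),\qquad N_\gamma(A)\in\mathfrak n_\gamma,
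\]
where $N_\gamma$ is affine in $A$, and the set of $A$ with $|N_\gamma(A)|\leq T$ has measure $O(T^2e^{-\|r\|})$.

Let $o_\gamma$ be a Euclidean unit vector along $\rho(\gamma)^{-1}o$. We claim that there is $c_0>0$ such that, for all but finitely many $\gamma\in\Gamma_j$,
\begin{equation}\label{inj}
|Nx\wedge x\wedge o_\gamma|\geq c_0|N|\qquad(x\in D_j,\ N\in\mathfrak n_\gamma).
\end{equation}
Along a sequence with poles $(a,b)$, the line of $o_\gamma$ converges to $\eta=\xi(b)$ by Lemma \ref{ns}. The spaces $\mathfrak n_\gamma$ converge to the nilpotent algebra fixing $\eta$. Its nonzero elements are the maps $x\mapsto\langle w,x\rangle\eta-\langle\eta,x\rangle w$, with $w\in\eta^\perp\setminus\R\eta$. The choice of $\Gamma_j$ ensures that $\eta\notin D_j$, so $\langle\eta,x\rangle\neq0$ on $D_j$ by \eqref{tangent}. Then $w\wedge x\wedge\eta\neq0$, and compactness gives \eqref{inj}.

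If $Z-A$ is radial at $\rho(\gamma)x$ with $x\in D_j\setminus\Lambda$, then Lemma \ref{field}(1) gives
\[
\big(Z(x)+\Ad_{\rho(\gamma)}^{-1}(\kappa c(\gamma)-A)x\big)\wedge x\wedge o_\gamma=0 .
\]
Since $Z(x)\wedge x$ is bounded on $D_j\setminus\Lambda$, \eqref{inj} forces $|N_\gamma(A)|=O(1+\|r\|)$. By \eqref{sum} and the Borel--Cantelli lemma, for almost every $A$ only finitely many tiles contain a radial point.

It remains to exclude radial points of one cusp tile accumulating at its ideal point $\eta$. In the limit, and because $o\notin\eta^\perp$, the class of $A\eta$ in $\eta^\perp/\R\eta$ would lie in the segment provided by Lemma \ref{field}(4). The map $A\mapsto A\eta$ is onto this plane, so such $A$ form a null set. There are only countably many cusp tiles.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
We first check that the two maps are immersions. The identity $E_\lambda(-z,E_\lambda(z,h))=h$ holds on $\R\times\T$, which settles the case $s<0$. By analytic continuation it holds on the component of $\{(z,h):E_\lambda(z,h)\in\QF\}$ containing $\R\times\T$. For $s=1$, Theorem \ref{hyp} joins $(i,h_+)$ to $(0,k_{\lambda,\mu})$ inside this set. So $E_\lambda(i,\cdot)$ has a left inverse near $h_+$. The same argument applies to $\mu$.

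By a dimension count, it now suffices to show that the cocycle $c$ above is a coboundary.

The normals $n_F$ span $\R^4$. Indeed their span is invariant, so by Lemma \ref{ns} it contains a point of $\Lambda$, and hence all of $\Lambda$. Any two distinct faces have independent normals, so they belong to a triple $F_1,F_2,F_3$ with independent normals $n_1,n_2,n_3$. Put
\[
g_{ij}=\langle\dot n_i,n_j\rangle+\langle n_i,\dot n_j\rangle,\qquad\text{so that } g_{ii}=0 .
\]
We claim that all $g_{ij}$ vanish. Suppose not. Choose $x_i$ in the open cone over $F_i$, and put $a_{ij}=\langle x_i,n_j\rangle<0$ for $i\neq j$. These six numbers range over an open subset of $\R^6$. The system
\[
c_ia_{ij}+c_ja_{ji}=g_{ij}\qquad(i<j)
\]
has determinant $\pm\Delta$, where $\Delta=a_{12}a_{23}a_{31}+a_{13}a_{32}a_{21}\neq0$. Its solution satisfies
\[
\Delta\,c_1=g_{12}a_{23}a_{31}+g_{13}a_{32}a_{21}-g_{23}a_{21}a_{31},
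\]
and similarly for $c_2,c_3$. These are nonzero polynomials in the $a_{ij}$, so we can choose the $x_i$ with all $c_i\neq0$. The vectors $w_i=\dot n_i-c_ix_i$ satisfy $\langle w_i,n_j\rangle+\langle n_i,w_j\rangle=0$ for all $i,j$. Hence there is $A\in\g$ with $An_i=w_i$, that is,
\[
(M_{F_i}-A)n_i=c_ix_i .
\]

Move $F_i$ into $\Hy^2$, and write $M_{F_i}-A=a+\kappa b$ with $a,b$ real. Then $ae_3=0$, and the tangential part of $\kappa(a+\kappa b)$ along $\Hy^2$ is $-sb$. The map $b\mapsto(\kappa b)e_3$ is an $\SL(\R)$-equivariant isomorphism $\mathfrak{sl}_2(\R)\to e_3^\perp$, so $b$ annihilates its own image. Thus $b$ is a nonzero rotation about $x_i$. By Lemma \ref{field}(3), the Pogorelov transform of $Z-\kappa A$ has a centre at each of $x_1,x_2,x_3$.

Having a centre in each $F_i$ is an open condition on $A$. By Lemma \ref{band}, we can perturb $A$ so that both hypotheses of Proposition \ref{count} hold. This contradiction proves the claim.

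Since the normals span and their products have zero variation, there is $A\in\g$ with $\dot n_F=An_F$ for every face $F$. By \eqref{equiv},
\[
\dot n_{\gamma F}=c(\gamma)\rho(\gamma)n_F+\rho(\gamma)\dot n_F .
\]
Therefore $c(\gamma)=A-\Ad_{\rho(\gamma)}A$. \qed

\section{Transition of holonomy}\label{s:hol}

Fix a filling pair $(\lambda,\mu)$ and write $k=k_{\lambda,\mu}$.

\begin{prop}\label{metrics}
There are real-analytic maps $h_\pm:I\to\T$ with $h_\pm(0)=k$ which solve \eqref{E}. For $s\leq0$, this is the only solution. For $s\neq0$, $h_\pm(s)$ are the boundary metrics of the unique convex core structure in $\X_s$ with normalized bending data $(\lambda,\mu)$.
\end{prop}

\begin{proof}
\emph{Near $s=0$.} Take a holomorphic chart of $\QF$ around a point of $\T$, real on $\T$. In this chart, evaluate $E_\lambda(z,h_+)-E_\mu(-z,h_-)$ at $\kappa$. The two coefficients in \eqref{eval} form a real-analytic map $\Psi(s,h_+,h_-)$, whose zeros are the solutions of \eqref{E}. We have
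\[
\Psi(0,h_+,h_-)=\big(h_+-h_-,\ Y_\lambda(h_+)+Y_\mu(h_-)\big).
\]
By Theorem \ref{kerck}, the only solution at $s=0$ is $(k,k)$, and the derivative of $\Psi$ in $(h_+,h_-)$ is invertible there. So the solutions near $(0,k,k)$ form one real-analytic graph over an interval around $0$.

\emph{For $s>0$.} Theorem \ref{hyp} provides a continuous solution on $(0,\pi^2/m^2)$ which tends to $(k,k)$ as $s\to0$. It therefore agrees with the preceding graph for small $s$. At any other point, Theorem \ref{rigid} and the implicit function theorem show that the nearby solutions form a real-analytic graph. Our continuous solution is thus real-analytic.

\emph{For $s<0$.} Let $\mathcal S$ be the set of all solutions $(s,h_+,h_-)$ with $s\leq0$. By Theorems \ref{mess} and \ref{rigid} and the first step, $\mathcal S\to(-\infty,0]$ is a local homeomorphism with real-analytic local inverses. We show that it is proper.

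For a solution with $s=-t^2$, $t>0$, put $X=E_\lambda(-t,h_+)=E_\mu(t,h_-)$. Then $E_\lambda(2t,X)=E_\mu(-2t,X)$. Lemma \ref{length} in the Appendix, applied to $(2t\lambda,2t\mu)$, gives
\[
l_\nu(X)^2\leq C\,\big(1+2t\,l_\nu(X)\big)\,i(\lambda,\mu)\qquad\text{for }\nu=\lambda,\mu .
\]
When $t$ is bounded, so is $l_\lambda(X)+l_\mu(X)$. Hence $X$, $h_+$ and $h_-$ stay in a compact set. A limit of solutions is again a solution; at $s=0$ this follows from the continuity of $\Psi$.

So $\mathcal S\to(-\infty,0]$ is a covering. Its fibre over $0$ is one point, and it is therefore a homeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hol}]
Extend $h_\pm$ holomorphically to a complex neighbourhood of $I$, with values in $\QF$. The cross in the statement is $\{z:-z^2\in I\}$. Near it, define
\begin{equation}\label{Rz}
\mathcal R(z)=E_\lambda\big(z,h_+(-z^2)\big)=E_\mu\big(-z,h_-(-z^2)\big).
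\end{equation}
The second equality holds for real $z$ by \eqref{E}, and hence on a connected neighbourhood of the cross. The values on the cross lie in the open set $\QF$, so the same holds on a smaller neighbourhood. The first two assertions now follow from Proposition \ref{metrics}.

Finally, $\mathcal R(0)=k$ and $\mathcal R'(0)=Y_\lambda(k)=-Y_\mu(k)$. Proposition \ref{pleated} below checks that this is the holonomy of an HP convex core with the required bending data.
\end{proof}

The laminations may also be allowed to vary.

\begin{prop}
The metrics $h_\pm$ depend continuously on $(s,\lambda,\mu)$, for $(\lambda,\mu)$ filling and $s\in I$. They are jointly real-analytic in $s$ and in the weights of the connected components of $\lambda$ and $\mu$.
\end{prop}

\begin{proof}
The traces of $E_\lambda(z,h)$ are locally bounded, by \eqref{ode}, and continuous in $\lambda$ for real $(z,h)$. By Vitali's theorem, they and their derivatives are continuous in $\lambda$ for complex $(z,h)$. So the implicit function theorem applies above with $(\lambda,\mu)$ as a continuous parameter.

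Continuity follows from uniqueness when $s<0$, and from Theorem \ref{hyp} when $s>0$. Near $s=0$, the local solution for each pair agrees with $h_\pm$ for $s\leq0$, and hence for $s>0$ by analyticity. Finally, \eqref{ode} depends analytically on the weights, so the implicit function theorem gives the last assertion.
\end{proof}

\section{Transition of the convex core and of the developing map}\label{s:dev}

\subsection{Pleated surfaces}
Take the domain of $\mathcal R$ simply connected and invariant under $z\mapsto-z$ and $z\mapsto\bar z$. The two representations in \eqref{Rz} are conjugated to $\sigma_{\mathcal R(z)}$ by holomorphic maps $g_\pm(z)\in\SL(\C)$ with $g_\pm(0)=1$. These maps are real for real $z$. Using \eqref{eval}, define
\begin{gather*}
\rho_s=\sigma_{\mathcal R(\kappa)},\\
B^+_s(S)=g_+(\kappa)B_\lambda(\kappa,h_+(s);S),\qquad B^-_s(S)=g_-(\kappa)B_\mu(-\kappa,h_-(s);S).
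\end{gather*}
As $4\times4$ matrices, $\rho_s(\gamma)$ and $B_s^\pm(S)$ are real-analytic on $I$. Let $f_s^\pm(p)=B_s^\pm(S)p$ be the corresponding bending maps.

Evaluating local lifts of $\zeta_{\mathcal R(z)}(\theta)$ at $\kappa$ shows that the limit map $\xi_s(\theta)$ of $\rho_s$ is jointly continuous, and real-analytic in $s$. In particular, $K_s$ is continuous in the Hausdorff topology.

\begin{prop}[Transition of pleated surfaces]\label{pleated}
For every $s\in I$, $K_s$ has interior points and $f_s^\pm$ is a homeomorphism onto $\partial_\pm K_s$. The map $(p,s)\mapsto f_s^\pm(p)$ is continuous. Each bending line, and the plane of each face, depends real-analytically on $s$.
\end{prop}

\begin{proof}
The solution of \eqref{ode} depends continuously on the metric and on its endpoint, apart from the choice within an atom. That choice does not move the corresponding leaf, so $f^\pm_s$ is jointly continuous. The analyticity assertions follow from those for $\xi_s$ and $B^\pm_s$. For $s\neq0$ the first assertion is contained in Proposition \ref{metrics}.

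Let $s\to0$. In the limit, the image of each stratum is the convex hull of points of $\Lambda_0$, and it lies in a support plane of $K_0$. So $f_0^\pm(\Hy^2)\subset\partial K_0$. Since $B_0^\pm\equiv1$ modulo $\kappa$, the maps $f_0^\pm$ are sections of the vertical projection $\HP\to\Hy^2$. By their construction, $f_0^+$ is the graph of a concave function and $f_0^-$ of a convex one. Neither is affine, as $\lambda,\mu\neq0$. They are therefore the upper and lower boundary components of $K_0$, which has interior points.
\end{proof}

\subsection{Developing map}
From now on, realize $\lambda$ and $\mu$ as geodesic laminations for $k$, and identify $\widetilde\Sigma$ with $\Hy^2$ using this metric.

\begin{lemma}\label{straighten}
There are homeomorphisms $j_s^\pm:\widetilde\Sigma\to\Hy^2$, continuous in $s\in I$ and equivariant for $\sigma_{h_\pm(s)}$, with $j^\pm_0=\mathrm{id}$, which map each leaf of $\lambda$, respectively $\mu$, onto its geodesic representative.
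\end{lemma}

\begin{proof}
We treat $\lambda$. By composing local families, it suffices to construct such maps from the metric $h_+(s_0)$ to $h_+(s)$ for $s$ near $s_0$. Choose equivariant diffeomorphisms between these metrics, isometric near the cusps, continuous in $s$ in the $\mathcal C^2$ topology, and equal to the identity at $s_0$. They send geodesics to curves of uniformly small curvature. Such a curve projects orthogonally and homeomorphically onto the geodesic with the same endpoints. This defines the maps, continuously, on a lamination $\hat\lambda$ as in Lemma \ref{field}.

Cut each complementary ideal triangle into three spikes and the central triangle spanned by the contact points of its incircle. Foliate each spike by the chords joining points on a common horocycle. Send each chord, with constant speed, to the chord between the images of its endpoints. Extend to the central triangle by coning from its barycentre.

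The resulting map is an equivariant bijection. Central triangles are locally finite, and the chords become short where distinct triangles accumulate. So the map is jointly continuous in the point and in $s$. It is a homeomorphism by invariance of domain.
\end{proof}

\begin{theorem}[Transition of geometric structures]\label{dev}
There are $\rho_s$-equivariant homeomorphisms $D_s:\widetilde\Sigma\times[0,1]\to K_s\setminus\Lambda_s$, continuous in $s\in I$, such that
\[
D_s(\cdot,1)=f_s^+\circ j_s^+,\qquad D_s(\cdot,0)=f_s^-\circ j_s^- .
\]
\end{theorem}

\begin{proof}
Put $C_s=(K_s\setminus\Lambda_s)/\Gamma$, and let $\overline C_s$ be obtained by adding a point at the end of each cusp region. By Lemmas \ref{ns} and \ref{cusps}, the union of the $\overline C_s$ is a locally compact Hausdorff space over $I$, with compact connected fibres. The fibres are locally triangulable: they are manifolds with boundary, except that each added point has a neighbourhood which is a cone over an annulus.

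The projection to $I$ is a topological submersion, that is, a product near each point of the total space. This is clear at interior points. At boundary points it follows by radial projection from an interior point of $K_s$, since $K_s$ varies continuously. At added points it follows from the coordinates $(u_2\bmod1,\ u_3/w_j,\ u_1-u_2^2)$.

The projection is also proper. Indeed, the frontier of a compact neighbourhood of one fibre misses all nearby fibres, and these are connected.

A proper topological submersion between locally compact Hausdorff spaces, with locally triangulable fibres, is a fibre bundle \cite[\S6]{Sie}. Our base is an interval, so the bundle is trivial. Homeomorphisms preserve the added points, which are the only non-manifold points. We obtain a continuous family of homeomorphisms $T_s:C_0\to C_s$ with $T_0=\mathrm{id}$.

Identify $C_0$ with $\Sigma\times[0,1]$ by parametrizing the vertical segments from $f_0^-$ to $f_0^+$ affinely. The maps $b_s^\pm=T_s^{-1}\circ f_s^\pm\circ j_s^\pm$ then give continuous paths of homeomorphisms of $\Sigma$ with $b_0^\pm=\mathrm{id}$. Define
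\[
D_s(p,r)=\begin{cases}T_s\big(b^+_{(2r-1)s}(p),r\big)&\text{if }r\geq1/2,\\ T_s\big(b^-_{(1-2r)s}(p),r\big)&\text{if }r\leq1/2,\end{cases}
\]
and lift continuously to the universal covers.
\end{proof}

\section{Double of the convex core structure}\label{s:double}

\subsection{Doubling the holonomy and the developing map}
View $\Sigma\times\mathbb S^1$ as two copies of $\Sigma\times[0,1]$, glued along their upper boundaries at $\Sigma\times\{1\}$ and their lower boundaries at $\Sigma\times\{-1\}$. Then $M$ is obtained by gluing only along the open faces.

Let $r=\mathrm{diag}(1,1,1,-1)$, which acts by $X\mapsto\bar X$. The reflection of $\X_s$ in the plane of a face $F$ is
\[
r_F(s)=B_s^\pm(F)\,r\,B_s^\pm(F)^{-1},
\]
and it is real-analytic in $s$. Near the face $F$, use the chart equal to $D_s$ on the first copy and to $r_F(s)D_s$ on the second. Since $K_s$ lies on one side of that plane, this chart is a homeomorphism onto an open set. These charts extend over the interiors of both copies, and they cover $M$. The structure $\mathcal P_s$ which they define is the \emph{doubled convex core structure}. For multicurves it is the structure of \cite{Diaf}.

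By Theorem \ref{dev}, the domains of the charts do not depend on $s$, and the charts are continuous in $s$. The transition maps are words, independent of $s$, in the matrices $\rho_s(\gamma)$ and $r_F(s)r_{F'}(s)$. So $(\mathcal P_s)$ is a real-analytic path.

\subsection{The singular locus}
Let $\alpha$ be a geodesic arc transverse to $\lambda$ which joins two distinct faces $F,F'$. Push it into the interior and double it to get a loop in $M$. Its holonomy, for a suitable orientation, is conjugate to $r_Fr_{F'}$. Let $B(z)$ be the solution of \eqref{ode} along $\alpha$ for the metric $h_+(-z^2)$. Since $rgr=\bar g$, this holonomy is conjugate to
\begin{equation}\label{merid}
B(-\kappa)B(\kappa)^{-1}.
\end{equation}
If $\alpha$ crosses just one leaf, of weight $a$, then \eqref{merid} is a rotation of normalized angle $-2a$. Near that leaf, the structure is the double of a wedge of normalized exterior angle $a$. The same holds for $\mu$. Closed leaves of a measured lamination are isolated, so they are cone singularities with the angles stated in Theorem \ref{main}.

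\subsection{Geometry of cusps}
In the coordinates of \eqref{cusp}, the set $\{-q_s\geq R'\}$ is a horoball of $\X_s$. For large $R'$, its part between the planes $u_3=0$ and $u_3=w_j$ lies in $H_j(R)$. The reflections in these planes preserve the horoball, and their product is a unipotent matrix with upper right entry $\pm2\kappa w_j$. So the double of this region, modulo $\gamma_j$, is the quotient of the horoball by
\[
\left\{\begin{pmatrix}1&\omega\\0&1\end{pmatrix}:\ \omega\in\mathbb Z+2\kappa w_j\mathbb Z\right\}.
\]
This group acts freely, properly and cocompactly on the horosphere. The quotient is a cusp in the sense of \cite{RS,Diaf}.

\begin{proof}[Proof of Theorem \ref{main}]
We have constructed the path and described its cone singularities and cusps. Its bending data and their uniqueness property are given by Propositions \ref{metrics} and \ref{pleated}. Maximality of $I$ is part of Theorem \ref{hyp}.

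A real-analytic function of $t|t|$ is locally $\mathcal C^{1,1}$ in $t$. To see that this is optimal, consider $J(z)=B(-z)B(z)^{-1}$ as in \eqref{merid}. We have $J(-z)=J(z)^{-1}$, so $\tr J$ is even. Moreover $J(z)=1-2zb+O(z^2)$, where $b=\int_\alpha e_\ell(k)\,d\lambda$. The leaves crossing $\alpha$ are disjoint and coherently oriented, so $\tr(e_\ell e_{\ell'})\geq1/2$ and $\tr(b^2)>0$. Thus $\tr J(z)=2+2z^2\tr(b^2)+O(z^4)$. The trace of \eqref{merid} on $\R^4$ is therefore
\[
\big(\tr J(\kappa)\big)^2=4-8\tr(b^2)\,t|t|+O(t^4).
\]
This conjugacy invariant is not $\mathcal C^2$ at $t=0$.
\end{proof}

\section{Appendix: a length estimate}

For closed surfaces, the next estimate is due to Bonsante and Schlenker \cite{BS}. We give a proof which allows punctures. It uses Theorem \ref{rigid}, but nothing from Section \ref{s:hol} onwards.

\begin{lemma}\label{length}
There is $C=C(\Sigma)$ with the following property. If $\lambda,\mu$ fill and $X\in\T$ satisfies $E_\lambda(1,X)=E_\mu(-1,X)$, then
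\[
l_\nu(X)^2\leq C\,(1+l_\nu(X))\,i(\lambda,\mu)\qquad\text{for }\nu=\lambda,\mu .
\]
\end{lemma}

\begin{proof}
Put $X'=E_\lambda(1,X)$. Both laminations have the same length on $X$ and $X'$, and exchanging $X$ with $X'$ exchanges their roles. So it suffices to treat $\nu=\lambda$. The metrics $E_\lambda(\frac12,X)$ and $E_\mu(-\frac12,X)$ solve \eqref{E} for $s=-\frac14$. This solution is nondegenerate by Theorems \ref{mess} and \ref{rigid}, so it persists when $(\lambda,\mu)$ is perturbed. By density we may assume that $\lambda$ and $\mu$ are weighted multicurves.

Let $\phi$ be the circle homeomorphism conjugating $\sigma_X$ to $\sigma_{X'}$. It is the boundary value of both the left earthquake along $\lambda$ and the right earthquake along $\mu$. For $p\in\Hy^2$ outside the lift of $\mu$, let $J_p$ be the isometry given by the right earthquake at $p$. In the visual angle $\theta$ at $p$, the map $J_p^{-1}\phi$ lifts to an increasing map $\theta\mapsto\theta-D(\theta)$, where $D\geq0$ and $D$ vanishes somewhere. For $p$ on a leaf of $\lambda$, let $D_\pm(p)$ be the values of $D$ in the two directions of the leaf. Monotonicity gives
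\begin{equation}\label{range}
|D_+-D_-|\leq\pi,\qquad \min(D_+,D_-)\leq\pi .
\end{equation}

\emph{An upper bound.} Follow a component $\alpha$ of $\lambda$ in the direction $+$. Its image under the right earthquake consists of geodesic segments. We join them by segments along the leaves of $\mu$, of total length $i(\alpha,\mu)$ per period. The number $D_+$ is the angle between a segment of the first kind and the direction of the ideal point $\phi(\alpha^+)$.

Along these segments $D_+'=\sin D_+$, and the Busemann function of $\phi(\alpha^+)$ decreases at rate $\cos D_+$. Along a joining segment the direction is parallel transported, and both quantities change by at most its length. Over one period, $D_+$ returns to its value and the Busemann function decreases by $l_\alpha(X')=l_\alpha(X)$. The same applies to $D_-$. Hence
\[
\int_\alpha\sin D_\pm\leq i(\alpha,\mu),\qquad\int_\alpha(1-\cos D_\pm)\leq i(\alpha,\mu).
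\]
On the compact set defined by \eqref{range} and $D_\pm\geq0$, the function $2-\cos D_+-\cos D_-$ vanishes only at the origin. So there is a universal $C_1$ with
\[
D_++D_-\leq2(\sin D_++\sin D_-)+C_1(2-\cos D_+-\cos D_-).
\]
Let $\mathfrak m$ be the length measure on the leaves of $\lambda$, multiplied by their weights. Its mass is $l=l_\lambda(X)$, and we have shown that
\begin{equation}\label{upper}
\int(D_++D_-)\,d\mathfrak m\leq C_2\,i(\lambda,\mu).
\end{equation}

\emph{A lower bound.} In the upper half-plane, put $p=i$ on the leaf $(0,\infty)$. Fix a universal $r_0\leq1$ such that a geodesic to the right of this leaf which meets the ball $B(i,r_0)$ has endpoints $x_1\leq\frac12$ and $x_2\geq4$. Let $n(p)$ be the total weight of the leaves of $\lambda$ meeting $B(p,r_0)$. Write $n(p)=n_++n_-$ according to the side, dividing the weight of $(0,\infty)$ equally.

Let $\psi$ be $\phi$ followed by a M\"obius map, chosen so that $\psi$ fixes $0$ and $\infty$. The number $\varsigma=\log|\psi(1)/\psi(-1)|$ does not depend on this choice. Normalize $\psi$ as the left earthquake based at the middle of the atom on $(0,\infty)$. Every leaf on the right moves points in the positive direction, so ignoring leaves can only decrease $\psi(1)$. The leaves counted in $n_+$ act on $[1,2]$ with speed
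\[
\frac{(x-x_1)(x_2-x)}{x_2-x_1}\geq\frac14 .
\]
Thus $\psi(1)\geq\min(2,1+n_+/4)$. Symmetrically, $1/|\psi(-1)|\geq\min(2,1+n_-/4)$. Hence $\varsigma\geq c_1\min(1,n(p))$ for a universal $c_1>0$.

If $D_++D_-$ is small, we may instead take $\psi=gJ_p^{-1}\phi$ with $g$ within $O(D_++D_-)$ of the identity. Since $D\geq0$, this gives $\varsigma\leq C_3(D_++D_-)$. Whether or not $D_++D_-$ is small, we conclude that
\begin{equation}\label{lower}
D_+(p)+D_-(p)\geq c_2\min(1,n(p)).
\end{equation}

\emph{Conclusion.} For $x\in X$, let $N(x)$ be the mass, for the lift of $\mathfrak m$, of the ball of radius $r_0/2$ around a lift of $x$. Let $A_0$ be the area of this ball. Then $\int_XN=A_0l$, and $N(x)\leq n(p)$ for every point $p$ of a leaf in the ball. By unfolding and Jensen's inequality,
\[
A_0\int\min(1,n)\,d\mathfrak m\geq\int_XN\min(1,N)\geq\int_X\frac{N^2}{1+N}\geq\frac{(A_0l)^2}{2\pi|\chi(\Sigma)|+A_0l}.
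\]
Together with \eqref{upper} and \eqref{lower}, this proves the lemma.
\end{proof}

\end{document}
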